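\documentclass[12pt]{amsart}

\usepackage{amsmath, amssymb}

\newcommand{\bC}{{\mathbb C}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\fsl}{{\mathfrak{sl}}}
\newcommand{\pd}{\partial}
\newcommand{\cor}[1]{\langle {#1} \rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{Theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

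\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\begin{document}

\title[Local Mirror Symmetry for Donaldson-Thomas Invariants]
{Local Mirror Symmetry for Donaldson-Thomas Invariants of Local $\bP^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Exponential networks on the mirror curve of local $\bP^2$ are shown to compute
its generalized Donaldson-Thomas invariants,
everywhere on the K\"ahler moduli space and for all charges other than multiples of the point class.
This was predicted by Eager-Selmani-Walcher and Banerjee-Longhi-Romo.
The main step holds for the generic mirror curve of any toric Calabi-Yau threefold:
the jumps of its networks are well defined and obey the Kontsevich-Soibelman wall-crossing formula.
\end{abstract}

\maketitle

\section{Introduction}

The mirror of a toric Calabi-Yau threefold is described by a curve $\Sigma \subset (\bC^*)^2$,
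its projection to the $x$-line, and the differential $\ln y \, dx/x$.
It was conjectured in \cite{BKMP, Bou-Mar} that these data give the Gromov-Witten invariants
in all genera through the Eynard-Orantin recursion.
Zhou \cite{Zho} and Chen \cite{Che} proved this for $\bC^3$ with one brane,
and the general case is now a theorem \cite{EO, FLZ}.

Local mirror symmetry is also expected to count the stable compact $D$-branes.
In the A-theory these are counted by the generalized Donaldson-Thomas invariants \cite{Joy-Son, KS1}.
They include the genus $0$ Gopakumar-Vafa invariants
and the Euler characteristics of moduli spaces of sheaves of all ranks on the compact divisors,
and they jump across walls in the K\"ahler moduli space.
Klemm, Lerche, Mayr, Vafa and Warner \cite{KLMVW} proposed that in the B-theory
such states are geodesics on a curve.
For the spectral curves of Hitchin systems,
Gaiotto, Moore and Neitzke \cite{GMN} turned this idea into a method of counting, by spectral networks.
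Eager, Selmani and Walcher \cite{ESW} introduced the version for mirror curves,
called exponential networks, and studied it for local $\bP^2$.
Banerjee, Longhi and Romo \cite{BLR1} then extracted BPS indices from the jumps of these networks,
and predicted that they are the Donaldson-Thomas invariants.
We will call this prediction the Exponential Network Conjecture.
It has been tested in examples in \cite{BLR1, BLR2}.
Its input is the same as that of the recursion.
Indeed, a network grows out of the branch points along the trajectories of the form
$(\ln y(z) - \ln y(P(z)))\, dx/x$, the denominator of the recursion kernel in \cite{Zho}.

For quadratic differentials the analogous statement is due to Bridgeland and Smith \cite{Bri-Smi},
and Horn and M\"oller \cite{Hor-Mol} derived the wall-crossing formula from the networks themselves.
Spectral networks of higher rank have been constructed under various hypotheses
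in \cite{Ion-Mor, Kuw, Cas-Nho}.
On a mirror curve the logarithm has infinitely many branches,
and a single crossing of two trajectories can emit infinitely many new ones.
As far as we know, the existence of the indices has not been proved in this setting,
nor has the conjecture for any threefold with a compact divisor.
We prove two results, whose terms are defined in Section 2.

\begin{Theorem} \label{thm:Main}
The Exponential Network Conjecture holds for local $\bP^2$.
For all $u$ with $u^3 \neq 27$, the networks on the curve $x + y + x^{-1}y^{-1} = u$
jump by the Kontsevich-Soibelman transformations
given by the Donaldson-Thomas invariants of the mirror stability condition.
\end{Theorem}

\begin{Theorem} \label{thm:WCF}
On every regular mirror curve the jumps of the exponential networks are well defined.
In a family of such curves they satisfy the support property and the
Kontsevich-Soibelman wall-crossing formula.
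\end{Theorem}

The precise form of Theorem \ref{thm:Main} is equation (\ref{eqn:Conjecture}).
It recovers from the mirror curve the invariant of every charge which is not a multiple of the class of a point.
Near $u = 0$ these are the invariants of the McKay quiver of $\bC^3/\bZ_3$.
As $u \to \infty$ they become those of Gieseker semistable sheaves on $\bP^2$,
among them the Gopakumar-Vafa numbers $3, -6, 27, -192, \dots$ (see \cite{BDLP}).
Multiples of the point class have trivial transformations, so the theorem does not determine their invariants.
For other toric threefolds we prove only Theorem \ref{thm:WCF}, and not the comparison with the A-theory.

We do not try to classify degenerate networks.
A network is regarded instead as a cocycle with values in a sheaf of nilpotent groups.
We show that the classes of such cocycles form a torsor under the group in which the jumps should lie,
and Theorem \ref{thm:WCF} follows.
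The calculation behind this is an elementary case of the microlocal Morse lemma \cite{Kas-Sch}.
For Theorem \ref{thm:Main} we follow a discrepancy between the two theories
in the direction of decreasing mass until it reaches a conifold point, where both sides can be computed.
That a spectrum should be determined in this way is the principle of attractor flows \cite{KS2}.
It was established for the Donaldson-Thomas invariants of local $\bP^2$ in \cite{Bou, BDLP}.
On the A-side we use the stability conditions of Bayer and Macr\`i \cite{Bay-Mac}
and the standard properties of Donaldson-Thomas invariants recalled in \S \ref{sec:DT}.

\section{Exponential Network Conjecture for Mirror Curves}

This section defines the networks and their jumps, and states the conjecture.
The construction of \cite{GMN, BLR1} is put in a form that does not require a choice of branch cuts.

\subsection{Mirror curves}

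Let $T = (\bC^*)^2$, let $\Sigma \subset T$ be the zero locus of a Laurent polynomial $H(x,y)$,
and let $\pi: \Sigma \to C = \bC^*$ be the $x$-projection.
We call $\Sigma$ {\em regular} if:
\begin{itemize}
\item[(i)] the Newton polygon of $H$ is two-dimensional and has no horizontal side,
and the polynomials attached to its sides have simple roots;
\item[(ii)] $\Sigma$ is smooth, and the ramification points of $\pi$ are simple and have distinct images.
\end{itemize}
This is the situation for generic framing and generic moduli.
For example, the curve $x = y^a - y^{a+1}$ of \cite{Zho} is regular for integers $a \neq 0, -1$.
A regular curve is connected and $\pi$ is finite.
As $x \to 0$ or $\infty$, the ratio of the values of $y$ on two different sheets has a limit in $\bP^1 - \{1\}$.
Families of regular curves will always have a fixed Newton polygon.

The charge lattice is $\Gamma = H_2(T, \Sigma; \bZ)$, with central charge and pairing
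\be \label{eqn:Z}
Z_\gamma = \frac{1}{4\pi^2} \int_\gamma \frac{dy}{y} \wedge \frac{dx}{x},
\qquad \cor{\gamma, \beta} = \pd \gamma \cdot \pd \beta.
\ee
The kernel of $\pd: \Gamma \to H_1(\Sigma)$ is generated by the class $\delta$ of the compact torus,
oriented so that $Z_\delta = 1$.

\subsection{Solitons}

A {\em soliton} $a$ over $x \in C$ consists of two points $p, p' \in \pi^{-1}(x)$,
a number $\eta$ with $e^\eta = y(p')/y(p)$, and a $2$-chain in $T$.
The boundary of the chain must be a $1$-chain $\pd a$ on $\Sigma$ from $p$ to $p'$,
minus the path $(x, y(p)e^{s\eta})$, $0 \leq s \leq 1$.
Two chains are identified if their difference vanishes in $\Gamma$.
The solitons over $x$ form a groupoid, the sum $a + a'$ being defined when $a$ ends where $a'$ starts.
A soliton is {\em closed} if $p = p'$ and $\eta = 0$. It is then an element of $\Gamma$.

The space $\cS$ of solitons is a covering space of $\Sigma \times_C \Sigma$.
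The integral in (\ref{eqn:Z}) defines an additive function $Z$ on $\cS$, and
\be
dZ = \frac{\eta}{4\pi^2} \frac{dx}{x}.
\ee
We call $|Z|$ the {\em mass}.
Let $C^\circ \subset C$ be the complement of the branch points.
On the non-closed solitons over $C^\circ$,
define a vector field $\xi_\theta$ by $dZ(\xi_\theta) = e^{i\theta}$.

The function $y \pd_y H$ has simple zeros at the ramification points and no other zeros on $\Sigma$.
Its square root defines a local system $\cL$ of rank one over $\bQ$ on their complement.
Let $\cA$ be the locally constant sheaf of algebras on $C^\circ$ with stalks
$$\bigoplus_a \Hom(\cL_p, \cL_{p'}) X^a.$$
Here $X^aX^{a'} = X^{a+a'}$ if the sum is defined, and the product is zero otherwise.
For $\gamma \in \Gamma$ we write $X^\gamma$ for the sum over all sheets. It is central.

\subsection{Branch points}

Fix a small disc $D_b$ around each branch point $b$.
The connected components of $\cS$ over $D_b$ will be called {\em blocks}.
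A block contains exactly one soliton over $b$, its {\em center}.
It is {\em critical} if its center is a closed soliton $\gamma$ at the ramification point.
The non-closed solitons in the critical block with $\gamma = 0$ will be called {\em short}.
Over each point of $D_b - \{b\}$ there are two of them, $a$ and $-a$,
and $Z(a) = \zeta^{3/2}$ for a holomorphic coordinate $\zeta$ at $b$.
The critical block of $\gamma$ consists of $\gamma$ and $\gamma \pm a$.
We take $D_b$ so small that short solitons have mass less than $1/2$.
By regularity, for some $c > 0$,
\be \label{eqn:Eta}
|\eta| \geq c \quad \text{on all non-closed solitons outside the critical blocks.}
\ee

Along three rays from $b$ there is a short soliton $a$ with $Z(a) \in e^{i\theta}\bR_{>0}$.
These are the {\em primary rays} of phase $\theta$.
Normalize $X^a$ by transporting $\cL$ clockwise around the ramification point,
and insert the factor $1 + X^a$ in the parallel transport of $\pi_*\cL$
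whenever a ray is crossed counterclockwise.
The new monodromy around $b$ is
\be \label{eqn:Airy}
\begin{pmatrix} 1 & -1 \\ 0 & 1 \end{pmatrix}
\begin{pmatrix} 1 & 0 \\ 1 & 1 \end{pmatrix}
\begin{pmatrix} 1 & -1 \\ 0 & 1 \end{pmatrix}
\begin{pmatrix} 0 & 1 \\ -1 & 0 \end{pmatrix} = 1,
\ee
the last matrix being the old one.
Hence, if $\cA$ is reglued along the rays by conjugation with these factors,
then each block spans a constant sheaf, and this sheaf extends across $b$.

\subsection{Cones}

A continuous additive function $f: \cS \to \bR$ is {\em tame} if it is smooth over $C^\circ$,
if $|df|$ is at most a constant times $|dZ|$,
and if near each branch point $b$ it has the form $\re(c_b Z)$ on short solitons.
In particular it restricts to a linear function on $\Gamma$.
It is {\em $\theta$-increasing} if $df(\xi_\theta)$ has a positive lower bound.

Let $I$ be a closed interval of length less than $\pi$, possibly a point.
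An {\em $I$-cone} is a finite set $\Phi$ of tame functions, $\theta$-increasing for all $\theta \in I$,
with a distinguished member $f_0$ and the following two properties.
Put
$$K = \{a \in \cS \;|\; f(a) > 0 \text{ for all } f \in \Phi\}.$$
\begin{itemize}
\item[(K1)] For each $L$, the set where $f_0 \leq L$ and all $f \in \Phi$ are nonnegative is proper over $C$.
\item[(K2)] Given a neighborhood of the branch points,
every $a \in K$ with $f_0(a)$ small enough is short and lies over that neighborhood.
\end{itemize}
The set $K$ is closed under addition and under the forward flow of $\xi_\theta$ for $\theta \in I$,
and it contains the solitons on the primary rays.
If further tame increasing functions are added to $\Phi$, it remains an $I$-cone.

\begin{lemma} \label{lm:Cone}
Fix a norm on $\Gamma \otimes \bR$, and let $\theta$ be the midpoint of $I$.
There is an $I$-cone with $f_0 = \re(e^{-i\theta}Z)$
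such that $\|\gamma\|$ is at most a constant times $f_0(\gamma)$ on $K \cap \Gamma$.
\end{lemma}

\begin{proof}
Represent a basis of $H^1(\Sigma, \bR)$ by closed forms $\alpha_j$ which vanish over the discs $D_b$
and are constant multiples of $d \arg x$ on the ends of $\Sigma$.
Choose a partition of unity $\rho_1, \dots, \rho_N$ on $\Sigma$,
constant near the ramification points and independent of $|x|$ on the ends.
We require each $\rho_j$ to be supported either in the ramified component of some $\pi^{-1}(D_b)$
or in an open set on which $\pi$ is injective.
By (\ref{eqn:Eta}), the functions
$$\re Z, \qquad \im Z, \qquad \int_{\pd a} \alpha_j, \qquad \rho_j(p') - \rho_j(p)$$
are tame.
Let $\Phi$ consist of $f_0$ and all $f_0 \pm \epsilon h$, with $h$ in this list.
For small $\epsilon$ these are increasing, and where they are nonnegative we have $|h| \leq f_0/\epsilon$.

The integrals of the $\alpha_j$ bound the homology class of $\pd a$, and then $Z$ bounds the multiple of $\delta$.
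This gives (K1) and the estimate for $\|\gamma\|$.
Now let $a \in K$ with $f_0(a)$ small.
Some $\rho_j(p)$ is at least $1/N$, so $\rho_j(p') \neq 0$.
Hence $p = p'$, or both points lie in a ramified disc.
Closing up $\pd a$ in that disc gives a cycle with small periods, which is therefore null-homologous.
So $a$ differs from a zero or short soliton by some $k\delta$.
Since $Z(a)$ is small, $k = 0$ and (K2) follows.
\end{proof}

\subsection{Exponential networks}

A phase $\theta$ is {\em generic} if no soliton over a branch point has $Z \in e^{i\theta}\bR_{>0}$.
This excludes countably many phases, including those of all nonzero $Z_\gamma$.
A {\em wall} is a forward trajectory of $\xi_\theta$ on which $Z \in e^{i\theta}\bR_{>0}$,
with a weight $\mu X^a$ which is a flat section of $\cA$.
Crossing its image in $C$ from right to left gives the factor $\exp(\mu X^a)$.
Where walls overlap we add their weights, with signs given by the orientations.

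An {\em exponential network} of generic phase $\theta$ is a collection of walls such that:
\begin{itemize}
\item[(i)] it contains the {\em primary walls}, which prolong the primary rays,
and every other wall starts at a sum of two or more solitons lying on walls;
\item[(ii)] only finitely many walls start below any given mass;
\item[(iii)] at each point of $C^\circ$, the cyclically ordered product of the factors of the walls through
that point is $1$, to every order in the mass.
\end{itemize}
Condition (iii) is the homotopy invariance which fixes the soliton data in \cite{GMN, BLR1}.
By (i) and (ii), a tame $\theta$-increasing function is at least a fixed positive multiple of the mass on all walls.
So the walls lie in $K$ for every $I$-cone with $\theta \in I$.

\begin{lemma}
There is an exponential network of each generic phase.
\end{lemma}

\begin{proof}
We use the scattering algorithm of \cite{KS0}.
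Take the cone of Lemma \ref{lm:Cone} for $I = \{\theta\}$, and fix $L$.
Choose $\epsilon$ so that the elements of $K$ with $f_0 \leq \epsilon$ are short.
By (K1) and genericity, the elements of $K$ with $Z \in e^{i\theta}[\epsilon, L]$
avoid a neighborhood $U$ of the branch points.
Choose $w \leq \epsilon$ so that the elements of $K$ with $f_0 \leq w$ lie over $U$.

The primary walls satisfy (iii) up to mass $\epsilon$.
Suppose finitely many walls satisfy it up to mass $t$, where $\epsilon \leq t \leq L - w$.
They are real analytic, so up to mass $t + w$ it fails at only finitely many points.
At such a point the product is $1 + \sum \mu_a X^a$ with $Z(a) \in e^{i\theta}(t, t+w]$.
No such $a$ is closed, because $\theta$ is generic.
Start a new wall at each $a$, weighted so as to cancel this term.
Up to mass $t + w$ the new walls stay outside $U$.
So they meet only walls of mass greater than $w$, and they cause no new failure at this order.
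\end{proof}

\subsection{Stokes structures}

Fix an $I$-cone $\Phi$.
For $t \geq 0$ let $\fn_t \subset \cA$ be the subsheaf spanned by the $a \in K$ with $f_0(a) > t$.
Then $1 + \fn_0/\fn_t$ is a sheaf of nilpotent groups on $C^\circ$.
On a punctured neighborhood of $b$, the primary rays of any phase in $I$ define a torsor under it,
the {\em Airy torsor}.
The phase does not matter, since the rays can be rotated inside $K$.
Twisting $\fn_t$ by this torsor gives a subsheaf of a constant sheaf, by (\ref{eqn:Airy}).
We extend it to $b$ by taking as stalk the span of the blocks whose centers lie in $K$ and have $f_0 > t$.

A {\em Stokes structure} of level $t$ is a torsor under $1 + \fn_0/\fn_t$ on $C^\circ$,
together with a germ of an isomorphism with the Airy torsor at each $b$.
Two germs are identified when they differ by an element of the stalk of $1 + \fn_0/\fn_t$ at $b$.
Let $\cN_t(\Phi)$ be the set of isomorphism classes, and $\cN(\Phi)$ the inverse limit over $t$.
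A network of phase $\theta \in I$ defines an element $P_\theta \in \cN(\Phi)$.

Let $\fm$ be the span of the $X^\gamma$ with $\gamma \in K \cap \Gamma$, modulo those with $f_0(\gamma) > t$.
Let $G_t(\Phi)$ be the set of homomorphisms $g: H_1(\Sigma) \to 1 + \fm$.
Each $g$ gives an algebra automorphism
$$g_* X^\gamma = g(\pd \gamma) X^\gamma,$$
and the product $(gh)(c) = g(c) \cdot g_*(h(c))$ makes $G_t(\Phi)$ a unipotent group.
Its Lie algebra is spanned by the $X^\gamma v$ with $v \in H^1(\Sigma, \bQ)$, and
\be \label{eqn:Bracket}
[X^\gamma v, X^{\gamma'} v'] = X^{\gamma + \gamma'} \big( v(\pd \gamma') v' - v'(\pd \gamma) v \big).
\ee

This group acts on $\cN_t(\Phi)$ by multiplying each term of the parallel transport by the holonomy of $g$.
To be explicit, let $s_{ij}$ be the cocycle of a Stokes structure for a cover of $C$ by discs $U_i$.
Regard $g$ as a local system of rank one on $\Sigma$, trivialized over each $\pi^{-1}(U_i)$.
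Its transition functions $g_{ij}$ are diagonal sections of $1 + \fn_0/\fn_t$.
Let $\varphi_i$ be the automorphism over $U_i$ which multiplies $X^a$ by the holonomy along $\pd a$.
Then $\varphi_i(s) = g_{ij} \varphi_j(s) g_{ij}^{-1}$, so
\be \label{eqn:Action}
\varphi_i(s_{ij}) \, g_{ij}
\ee
is again a cocycle.
If $b \in U_i$, then $\varphi_i$ fixes the short solitons near $b$, and hence the Airy torsor.

\begin{proposition} \label{prop:Torsor}
If $L > 0$ is not in $\bQ f_0(\Gamma)$, then $G_L(\Phi)$ acts simply transitively on $\cN_L(\Phi)$.
\end{proposition}

This will be proved in Section 3.

\subsection{The jumps of the networks}

Let $\theta_1 < \theta_2$ be generic with $\theta_2 - \theta_1 < \pi$, and let $\Phi$ be a $[\theta_1, \theta_2]$-cone.
By Proposition \ref{prop:Torsor} there is a unique $A(\theta_1, \theta_2) \in \varprojlim G_L(\Phi)$ with
\be
P_{\theta_2} = A(\theta_1, \theta_2) \cdot P_{\theta_1}.
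\ee
By uniqueness it does not change when $\Phi$ is enlarged.
Two cones with distinguished functions $f_0$, $f_0'$ have a common enlargement containing
$Nf_0 - f_0'$ and $Nf_0' - f_0$ for large $N$, and for this enlargement the two inverse limits agree.
So $A(\theta_1, \theta_2)$ is independent of $\Phi$. Clearly
\be \label{eqn:Product}
A(\theta_1, \theta_3) = A(\theta_2, \theta_3) A(\theta_1, \theta_2).
\ee

We may add to $\Phi$ any function $\re(e^{-i\phi}Z)$ with $\theta_2 - \pi/2 < \phi < \theta_1 + \pi/2$.
Hence $\log A(\theta_1, \theta_2)$ involves only charges with $\arg Z_\gamma \in [\theta_1, \theta_2]$.
By Lemma \ref{lm:Cone}, $\|\gamma\|/|Z_\gamma|$ is bounded on these charges.
Therefore the coefficient of $X^\gamma$ in $\log A(\theta_1, \theta_2)$ stabilizes
as the interval shrinks to $\arg Z_\gamma$.
Its limit is the {\em jump}
$$J(\gamma) \in H^1(\Sigma, \bQ).$$
We set $J(\gamma) = 0$ if $Z_\gamma = 0$.
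For a sector $V$ of angle less than $\pi$, put
\be \label{eqn:AV}
A_V = \prod_{\ell \subset V} \exp \sum_{Z_\gamma \in \ell} X^\gamma J(\gamma),
\ee
where the rays $\ell$ are taken with their phases decreasing from left to right.
By (\ref{eqn:Product}), $A(\theta_1, \theta_2) = A_V$ for the sector between $\theta_1$ and $\theta_2$.

\begin{remark}
In \cite{GMN, BLR1} the BPS indices are read off from an automorphism $\mathcal K$ which carries the
parallel transport just before a critical phase to the one just after it.
Such an identity gives an isomorphism of Stokes structures.
The action is free, so $\mathcal K$ is the factor of (\ref{eqn:AV}) at that phase.
The signs of the twisted local systems used there are carried here by $\cL$.
\end{remark}

Now let the curve depend on a parameter $u$.
The two properties in Theorem \ref{thm:WCF} are the following \cite{KS1}.
\begin{itemize}
\item[(W1)] The ratio $\|\gamma\|/|Z_\gamma(u)|$ is bounded on the charges with $J_u(\gamma) \neq 0$,
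locally uniformly in $u$.
\item[(W2)] If no nonzero $Z_\gamma(u_0)$ lies on the boundary of $V$,
then each coefficient of $\log A_V(u)$ is constant near $u_0$.
\end{itemize}

\subsection{The conjecture for local $\bP^2$} \label{sec:DT}

Let
\be
H = x + y + \frac{1}{xy} - u, \qquad u \in M = \{u \in \bC \;|\; u^3 \neq 27\}.
\ee
The branch points are the roots of $x(x-u)^2 = 4$, and all these curves are regular.
Let $\omega = e^{2\pi i/3}$.
The thimbles $\gamma_0, \gamma_1, \gamma_2$ over the segments from $0$ to $3, 3\omega, 3\omega^2$
form a basis of $\Gamma$ at $u = 0$, with $\sum \gamma_j = \delta$ and $\cor{\gamma_j, \gamma_{j+1}} = -3$.
The kernel of the pairing is $\bZ\delta$,
and the monodromy is generated by the maps $\beta \mapsto \beta + \cor{\gamma_j, \beta}\gamma_j$.
One has $Z_{\gamma_j}(u) = t(\omega^{-j}u)$,
where $t(u)$ is real on $[0,3]$ and decreases there from $1/3$ to $0$.
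The function $t$ is a local coordinate at $u = 3$, and
\be \label{eqn:Conifold}
Z_{\gamma_1} = \frac{1}{2} + i\mathcal V - \frac{3}{2\pi i}\, t \ln t + t\, h(t),
\ee
with $h$ holomorphic and $\mathcal V = 0.46\ldots > 0$ (see \cite{Bay-Mac, BDLP}).

Let $\mathcal D$ be the derived category of coherent sheaves on $K_{\bP^2}$ supported on $\bP^2$.
We use two known facts.

\begin{itemize}
\item[(D1)] (\cite[Theorem 4]{Bay-Mac}, see also \cite{BDLP}.)
There is a map from the universal cover of $M$ to the space of stability conditions on $\mathcal D$,
under which deck transformations act by autoequivalences.
At $u = 0$ the heart has finite length, with simple objects
$$S_0 = \cO_{\bP^2}[-1], \qquad S_1 = \cO_{\bP^2}(-1)[1], \qquad S_2 = \Omega_{\bP^2}(1).$$
The isomorphism $K(\mathcal D) \cong \Gamma$, $[S_j] \mapsto \gamma_j$,
identifies the central charge and the Euler form with (\ref{eqn:Z}).
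\item[(D2)] (\cite{Joy-Son, KS1}, see \cite{BDLP} for this category.)
The rational Donaldson-Thomas invariants
$\bar\Omega_u(\gamma) = \sum_{k | \gamma} \Omega_u(\gamma/k)/k^2$
of these stability conditions are invariant under autoequivalences,
and they satisfy the support property and the wall-crossing formula.
\end{itemize}

Define signs $\sigma(\gamma)$ by $\sigma(\gamma_j) = -1$ and
$\sigma(\gamma + \beta) = (-1)^{\cor{\gamma, \beta}} \sigma(\gamma)\sigma(\beta)$.
They are invariant under monodromy.
In our notation, (D2) says that the functionals
$$J^{DT}_u(\gamma) = - \sigma(\gamma) \bar\Omega_u(\gamma) \cor{\gamma, \cdot} \in \Hom(\Gamma/\bZ\delta, \bQ)$$
are defined over $M$ and satisfy (W1) and (W2) for the bracket (\ref{eqn:Bracket}).
The Exponential Network Conjecture is the identity
\be \label{eqn:Conjecture}
J_u(\gamma)(\pd\beta) = - \sigma(\gamma) \bar\Omega_u(\gamma) \cor{\gamma, \beta},
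\qquad u \in M, \quad \gamma, \beta \in \Gamma.
\ee
When the charges on a ray $\ell$ pair to zero with each other, it says that the network jumps at $\ell$ by
$$X^\beta \mapsto X^\beta \prod_{Z_\gamma \in \ell}
\big(1 - \sigma(\gamma) X^\gamma\big)^{\Omega_u(\gamma) \cor{\gamma, \beta}}.$$

\section{Proof of the Wall-Crossing Formula}

Here $\Sigma$ is any regular curve. We prove Proposition \ref{prop:Torsor}, and then Theorem \ref{thm:WCF}.

\subsection{Cohomology calculations}

Fix an $I$-cone $\Phi$, a phase $\theta \in I$ and a level $L \notin \bQ f_0(\Gamma)$.
Let $w = L/n$ and $t \in \{0, w, \dots, L - w\}$, and put
$$W = \{a \in K \;|\; t < f_0(a) \leq t + w\}.$$
Let $\cJ$ be the sheaf $\fn_t/\fn_{t+w}$, reglued along the primary rays and extended to the branch points as above.
Conjugation by $1 + X^a$ is trivial on $\fn_t/\fn_{t+w}$ when $f_0(a) > w$.
So the regluing takes place in discs $D_b(w)$ which shrink to $b$ as $w \to 0$, and $\cJ$ is a sheaf on $C$.

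\begin{lemma} \label{lm:Cohomology}
For large $n$ and all $t$ as above,
$$H^*(C, \cJ) = \bigoplus_{\gamma \in W \cap \Gamma} X^\gamma H^*(\Sigma, \bQ).$$
\end{lemma}

\begin{proof}
We first find acyclic quotients of $\cJ$ supported near the branch points.
By (K1) only finitely many blocks matter,
so the closed sets $B$ below can be chosen before $w$.
Blocks of closed solitons on unramified sheets are not reglued.
There are three other cases.

{\em Case 1: the center has $\eta \neq 0$.}
On this block $\xi_\theta$ has a nonzero limit $\xi$ at $b$, which we regard as a constant vector field near $b$.
By tameness, every $f \in \Phi$ increases along $\xi$ near $b$, on each branch of the block.
Take a small closed rectangle $B$ around $b$ with two sides parallel to $\xi$.
Make it so narrow that $f_0$ is less than its central value on the side where $\xi$ enters,
and greater on the side where $\xi$ leaves.

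If $W$ misses the block over $D_b(w)$, then nothing is reglued and we do nothing.
Otherwise, as $w$ is small, $f_0 < t$ on the first of these sides and $f_0 > t + w$ on the second.
Consider a segment of $B$ parallel to $\xi$, possibly passing through $b$.
There the block's part of $\fn_t$ is a subsheaf of a constant sheaf.
Its stalks increase along the segment, starting from zero.
It is therefore a sum of constant sheaves on half-open intervals, extended by zero,
and it has no cohomology.
The same holds for $\fn_{t+w}$.
Hence the block's part of $\cJ$, restricted to $B$, is acyclic.

{\em Case 2: the block is critical, with center $\gamma \notin W$.}
Let $a$ be the soliton on a primary ray, and suppose $X^{\gamma - a} \in \fn_t$.
Then $\gamma \in K$ and $f_0(\gamma) > t$, so $f_0(\gamma) > t + w$.
Thus conjugation by $1 + X^a$ fixes $X^{\gamma - a}$ modulo $\fn_{t+w}$.
It also fixes $X^{\gamma + a}$.
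So nothing is reglued, the stalk at $b$ is zero, and again we do nothing.

{\em Case 3: the block is critical, with center $\gamma \in W$.}
By the choice of $L$ we have $t < f_0(\gamma) < t + w$.
Take a small disc $B = \{|\zeta| \leq r\}$, near which the block lies in $K$
and $f_0 = \re(c_bZ)$ on short solitons.
The reglued block is the constant sheaf of $2 \times 2$ matrices, times $X^\gamma$.
The scalars split off, and we consider the traceless part.

The zero set of $f_0$ on short solitons cuts $B$ into three sectors, each containing one primary ray.
In the $k$-th sector let $a_k$ be the short soliton with $f_0(a_k) > 0$.
Then $X^{a_k}$ spans a constant nilpotent line in $\fsl_2$.
Let $\fb_k$ be the Borel subalgebra containing it.
Any two of the $\fb_k$ are opposite, as one sees in the frame between their rays.
The traceless part of $\fn_{t+w}$ is the sum of the constant sheaves on the three sets
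$$\{f_0(a_k) > t + w - f_0(\gamma)\} \subset B.$$
Each of these is the product of an open and a half-open interval, so this sheaf is acyclic.
The traceless part of $\fn_t$ is the kernel of the surjection from the constant sheaf $\fsl_2$ on $B$
to the sum of the constant sheaves $\fsl_2/\fb_k$ on the three closed contractible sets
$\{f_0(a_k) \geq f_0(\gamma) - t\}$.
It is acyclic because
$$\fsl_2 \to \bigoplus_{k=1}^3 \fsl_2/\fb_k$$
is an isomorphism.
Hence the traceless part of this block in $\cJ$, restricted to $B$, is acyclic.

We may now replace $\cJ$ by the kernel of its map to the acyclic sheaves of Cases 1 and 3.
This kernel is the sum of a part spanned by closed solitons and a part spanned by non-closed ones.
The first part has a summand for each $\gamma \in W \cap \Gamma$.
It is the subsheaf of $X^\gamma \pi_*\bQ$ of sections which agree on the two ramified sheets over the discs $B$.
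The quotient of $\pi_*\bQ$ by it consists of sign local systems on the sets $B - \{b\}$, extended by zero.
These are acyclic, so the summand contributes $X^\gamma H^*(\Sigma, \bQ)$.

The second part is the direct image with proper supports of a local system on a set $W'$.
This set consists of the non-closed solitons of $W$ outside the pieces just removed, and it lies over $C^\circ$.
We modify $\xi_\theta$ so that its flow in $W$ does not cross the boundaries of those pieces.
In Case 1, make it equal to $\xi$ near $B$ by a partition of unity. All $f \in \Phi$ still increase.
In Case 3, $W$ meets the boundary of $B$ only near the three points where $f_0$ vanishes on short solitons.
There we make the field tangent to the boundary, keeping $f_0$ increasing.
This change takes place inside $K$, so $K$ is still preserved by the forward flow.

Now every flow line in $W'$ is a half-open interval which ends on the level $f_0 = t + w$.
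By (\ref{eqn:Eta}), $\ln|x|$ varies by a bounded amount along it.
Divide $W'$ into pieces according to the value of $\ln |x|$ at the endpoint,
using the integers and the open intervals between them.
The pieces have relatively compact images in $C$, and these form a locally finite family.
A half-open interval has no cohomology with compact supports, and so neither has any piece.
Thus the second part is acyclic.
\end{proof}

\subsection{Proof of Proposition \ref{prop:Torsor}}

We show by induction on $t = 0, w, \dots, L$ that $G_t(\Phi)$ acts simply transitively on $\cN_t(\Phi)$,
and that the automorphisms of a Stokes structure are the central elements $1 + \fm$.
There is nothing to prove at level $0$.

The ideal $\fn_t/\fn_{t+w}$ has square zero.
For $t \geq w$ this is clear, and for $t = 0$ it follows from (K2).
Let $P$ be a Stokes structure of level $t$.
Locally on $C$ it has a lift to level $t + w$, which is unique up to isomorphism.
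The sheaf of automorphisms of a lift which are trivial on $P$ is the twist of $\fn_t/\fn_{t+w}$ by $P$.
If $t \geq w$, this twist depends only on the reduction of $P$ to level $w$.
As $G_w(\Phi)$ is trivial by (K2), the induction shows that this reduction is given by the primary rays.
So the twist is $\cJ$, and the same is true for $t = 0$.

By the usual obstruction theory for torsors,
the obstruction to a global lift lies in $H^2(C, \cJ)$.
This group vanishes by Lemma \ref{lm:Cohomology}, because $\Sigma$ is not compact.
The lifts then form a torsor under $H^1(C, \cJ)$.
The automorphisms of $P$ are central and extend to every lift,
so distinct lifts remain distinct in $\cN_{t+w}(\Phi)$.
Since $\Sigma$ is connected, $H^0(C, \cJ)$ is spanned by central elements $X^\gamma$.
This gives the claim about automorphisms at level $t + w$.

Finally, by the lemma, $H^1(C, \cJ)$ is the kernel of the surjection $G_{t+w}(\Phi) \to G_t(\Phi)$.
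For $g$ in this kernel, use a single trivialization over each $D_b$.
Then $\varphi_i$ fixes the short solitons with $f_0 \leq w$,
and it fixes all other elements of $K$ modulo $\fn_{t+w}$.
So (\ref{eqn:Action}) is translation by the class of $g$ in $H^1(C, \cJ)$.
The induction is complete. \qed

\subsection{Variation of the curve}

Let $u$ be close to $u_0$.
Choose a compactly supported diffeomorphism of $C$, $C^1$-close to the identity,
which matches the branch points of the two curves and the coordinates $\zeta$ near them.
It lifts to the curves, and it identifies their spaces $\cS$ and their sheaves $\cA$.
The functions $Z_u$ and $Z_{u_0}$ then agree on short solitons near the branch points.
The function $\eta$ changes by a uniformly small amount, also on the ends.
So by (\ref{eqn:Eta}),
\be
|dZ_u - dZ_{u_0}| \leq \epsilon(u) \, |dZ_{u_0}| \quad \text{on } \cS,
\ee
where $\epsilon(u) \to 0$ as $u \to u_0$.
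Hence the two curves have the same tame functions,
and for a given tame function, being $\theta$-increasing is an open condition on $(u, \theta)$.
Therefore an $I$-cone $\Phi$ for $u_0$ is also a cone for nearby $u$ and a slightly larger interval,
with the same sets $\cN_L(\Phi)$ and the same group actions.

Cover the circle of phases by finitely many intervals, and use the cones of Lemma \ref{lm:Cone} for $u_0$.
They bound $\|\gamma\|/|Z_\gamma(u_0)|$ whenever $J_u(\gamma) \neq 0$ and $u$ is near $u_0$.
This gives (W1).

For (W2), by (W1) we may assume that the boundary phases $\theta_1, \theta_2$ of $V$ are generic for $u_0$.
Fix a $[\theta_1, \theta_2]$-cone $\Phi$ and a large level $L \notin \bQ f_0(\Gamma)$.
Only finitely many $\gamma \in K \cap \Gamma$ have $f_0(\gamma) \leq L$, and none of them has phase $\theta_j$.
Add to $\Phi$ the two functions $\re(e^{-i\phi}Z_{u_0})$ with $\phi = \theta_j \pm (\pi/2 - \epsilon)$.
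For small $\epsilon$ this gives a $\{\theta_j\}$-cone $\Phi_j$ for which $G_L(\Phi_j)$ is trivial.
By Proposition \ref{prop:Torsor}, $\cN_L(\Phi_j)$ is a single point.
Every network with $(u, \theta)$ near $(u_0, \theta_j)$ defines this point,
so all of them define the same element of $\cN_L(\Phi)$.
Thus $A_V(u)$ is constant up to level $L$ near $u_0$.
The same argument shows that $P_\theta$ does not depend on the choice of the network.
Theorem \ref{thm:WCF} is proved.

\section{Proof of Exponential Network Conjecture for Local $\bP^2$}

We return to the family of \S \ref{sec:DT}, and restrict $J_u(\gamma)$ to $\pd \Gamma \cong \Gamma/\bZ\delta$.
Restriction respects the bracket (\ref{eqn:Bracket}), so both $J$ and $J^{DT}$ satisfy (W1) and (W2).
We have to show that
$$\Delta_u(\gamma) = J_u(\gamma) - J^{DT}_u(\gamma)$$
is zero.

\subsection{The values near a conifold point}

The first half of the next proof is the calculation of \cite{GMN} for a single saddle connection.

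\begin{proposition} \label{prop:Initial}
There is $c_0 > 0$ such that, if $u$ is close to $3$, $\re t \neq 0$ and $0 < |kt| \leq c_0$, then
\be \label{eqn:Initial}
J_u(k\gamma_0) = J_u^{DT}(k\gamma_0) = \frac{(-1)^{k-1}}{k^2} \cor{k\gamma_0, \cdot}.
\ee
\end{proposition}

\begin{proof}
We take $k > 0$. The other case is the same with $-\gamma_0$ in place of $\gamma_0$.
As $u \to 3$, two branch points $b_1, b_2$ tend to $1$ and the third tends to $4$.
Fix disjoint small discs around $1$ and $4$.
A primary wall has mass at least $3c_0$ when it leaves its disc, with $c_0$ independent of $u$ and $\theta$.
Inside a disc, the primary walls are leaves of the foliation of a quadratic differential, so they do not cross.
Hence up to mass $3c_0$ a network of generic phase consists of primary walls.

After rescaling, the quadratic differential near $1$ tends to one of the form $c(z^2 - 1)dz^2$.
So at the phase $\theta_c = \arg t$ there is one segment $e$ of a leaf joining $b_1$ to $b_2$,
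and four other rays leave these two points.
Draw $e$ horizontally, with $b_1$ on the left.
Along $e$ let $a$ be the soliton coming from $b_1$, going from a sheet $p$ to a sheet $p'$,
and let $a'$ be the one coming from $b_2$. Then $a + a' = \gamma_0$.
For a phase $\theta_+$ slightly greater than $\theta_c$, the wall $a$ passes above the wall $a'$.
For a phase $\theta_-$ slightly smaller it passes below.

Crossing these walls upwards gives the factors $1 + X^a$ and $1 + X^{a'}$,
where $\cL$ is transported clockwise at $b_1$ and counterclockwise at $b_2$.
The function $(y\pd_yH)^2$ is $(x - b_1)(x - b_2)$ times a unit, so these two turns cancel.
Thus $X^aX^{a'}$ equals $s = X^{\gamma_0}$ on the sheet $p$.

Work at a level between $c_0$ and $2c_0$, with $f_0 = \re(e^{-i\theta_c}Z)$,
and slide the walls of $P_{\theta_\pm}$ inside $K$ to their positions at $\theta_c$.
In the frame $(p, p')$ in which $X^a$ is a matrix unit, the jumps across $e$ become
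\begin{align*}
\theta_-: \quad (1 + X^a)(1 + X^{a'}) & = \begin{pmatrix} 1 + s & 1 \\ s & 1 \end{pmatrix}, \\
\theta_+: \quad (1 + X^{a'})(1 + X^a) & = \begin{pmatrix} 1 & 1 \\ s & 1 + s \end{pmatrix}.
\end{align*}
The jumps across the two other rays at $b_i$ are unipotent and of opposite triangular types.
They are determined by the jump across $e$, because the monodromy around $b_i$ is trivial.
The germ at $b_i$ is the one congruent modulo $s$ to the standard germ.
It is unique, since the blocks of $\gamma_0, 2\gamma_0, \dots$ belong to the stalk at $b_i$.

Now let $g(c) = (1 + s)^{\pd\gamma_0 \cdot c}$,
and represent $\pd\gamma_0$ by the two lifts of $e$, which run to the right on $p'$ and to the left on $p$.
An upward path has intersection number $-1$ on the sheet $p$ and $1$ on the sheet $p'$.
The two detours which change sheets have intersection number $0$.
So $g$ carries the first matrix to the second.
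It keeps the other jumps unipotent, and it changes nothing modulo $s$.
Hence $g \cdot P_{\theta_-} = P_{\theta_+}$, and taking the logarithm gives the value of $J_u(k\gamma_0)$.

On the A-side, for $u \in [0, 3)$ we have $Z_{\gamma_0} = t > 0$ and
$\re Z_{\gamma_1} = \re Z_{\gamma_2} = (1 - t)/2 > 0$.
So for small $t$ with $\re t > 0$, the heart belonging to the half-plane $\re Z > 0$ is still the one in (D1).
When $t$ crosses the imaginary axis, this heart is replaced by its simple tilt at $S_0$.
By \cite{Bri} the tilt again has finite length and three simple objects, one of which is a shift of $S_0$.
The central charges of the other two stay close to $\frac{1}{2} \pm i\mathcal V$,
so this heart persists while $\re t < 0$.
In both hearts, the objects with class in $\bZ\gamma_0$ are the direct sums of one spherical simple object.
Therefore $\bar\Omega_u(k\gamma_0) = 1/k^2$.
As $\sigma(k\gamma_0) = (-1)^k$, this is (\ref{eqn:Initial}).
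\end{proof}

By the symmetry $(x, y, u) \mapsto (\omega x, \omega y, \omega u)$, the same holds at the other two conifold points.

\subsection{The lightest discrepancy}

\begin{lemma} \label{lm:Persist}
Suppose that $Z_\gamma(u_0) \neq 0$, and that $\Delta_{u_0}(\gamma') = 0$ for all $\gamma'$ which at $u_0$
have the same phase as $\gamma$ and smaller mass.
Then $\Delta_u(\gamma)$ is constant near $u_0$.
\end{lemma}

\begin{proof}
Take a narrow sector $V$ around $Z_\gamma(u_0)$.
By (W1), for $u$ near $u_0$ only finitely many charges enter the coefficient of $X^\gamma$ in $\log A_V(u)$,
and at $u_0$ they all lie on the ray of $\gamma$.
By (W2), on these charges $J_u$ is obtained by factoring $\exp \sum X^{\gamma'} J_{u_0}(\gamma')$
according to the phases at $u$.
So $J_u(\gamma) - J_{u_0}(\gamma)$ is given by a Lie polynomial in the terms of smaller mass.
The same polynomial applies to $J^{DT}$.
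\end{proof}

Let $\Lambda$ be the lattice $\bZ + \bZ(\frac{1}{2} + i\mathcal V)$.
Fix an open ray $\ell = e^{i\theta}\bR_{>0}$ which misses $\Lambda$.
Then $\ell$ is neither real nor imaginary.
Define
\be
m(u) = \min \{ |Z_\gamma(u)| \;|\; Z_\gamma(u) \in \ell, \ \Delta_u(\gamma) \neq 0\} \in (0, \infty].
\ee
The minimum exists by (W1), and it is $\infty$ if the set is empty.

The function $m$ is lower semicontinuous.
Indeed, let $u_n \to u$ and $m(u_n) \to m_0 < \infty$.
By (W1) we may assume that one charge $\gamma$ attains all the minima $m(u_n)$,
and then $Z_\gamma(u)$ is the point of $\ell$ of modulus $m_0$.
If $m(u) > m_0$, then Lemma \ref{lm:Persist} gives $\Delta(\gamma) = 0$ near $u$, which is false.

\subsection{The flow to the cusps}

\begin{proposition} \label{prop:Generic}
One has $m(u) = \infty$ for all $u \in M$.
\end{proposition}

\begin{proof}
Suppose not.
Give $M$ a complete conformal metric which is $|dt/t|$ near each conifold point and $|du/u|$ near $\infty$.
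Ekeland's variational principle \cite{Eke} applies to any lower semicontinuous function on a complete metric space
which is bounded below and not identically $\infty$.
It gives points $u_n$ such that
$$m(u_n) \leq \inf m + \frac{1}{n}, \qquad
m(u) \geq m(u_n) - \frac{1}{n} \operatorname{dist}(u, u_n) \quad \text{for all } u.$$
Let $\beta_n$ attain the minimum $m(u_n)$. It is not in $\bZ\delta$, because $\ell$ is not real.
By Lemma \ref{lm:Persist}, $m(u) \leq |Z_{\beta_n}(u)|$ for those $u$ near $u_n$ with $Z_{\beta_n}(u) \in \ell$.
Moving along this curve in the direction of decreasing mass, we get
\be \label{eqn:Slope}
|dZ_{\beta_n}(u_n)| \leq \frac{1}{n}.
\ee
After passing to a subsequence there are three cases.

First, let $u_n \to u \in M$.
Then $m$ attains its infimum at $u$, with some charge $\gamma \notin \bZ\delta$.
Up to a constant factor, $dZ_\gamma/du$ is the period over $\pd\gamma$ of the holomorphic form
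$dx/(xy\,\pd_yH)$ on the elliptic curve $\bar\Sigma$.
This period is not zero, because $\gamma$ is not in the kernel of the pairing.
So the mass of $\gamma$ can be decreased along $\ell$, and by Lemma \ref{lm:Persist} so can $m$.
This is a contradiction.

Next, let $u_n \to \infty$.
The curve $\bar\Sigma$ degenerates to a cycle of rational curves.
The periods of $u\,dx/(xy\,\pd_yH)$ form a lattice $\varpi(\bZ + \bZ\tau)$
with $\varpi \to 2\pi i$ and $\im \tau \to \infty$.
So $|u \, dZ_{\beta_n}/du|$ is bounded away from zero, contrary to (\ref{eqn:Slope}).

Finally, let $u_n$ tend to a conifold point, say $3$.
Use the branch $|\arg t| \leq \pi$, put $t_n = t(u_n)$, and write
$\beta_n = k_n\gamma_0 + l_n\gamma_1 + r_n\delta$.
By (\ref{eqn:Conifold}) and (\ref{eqn:Slope}),
$$t_n (k_n + l_n\tau_n) \to 0, \qquad \tau_n = -\frac{3}{2\pi i} \ln t_n + O(1).$$
The real part of $\tau_n$ is bounded, and its imaginary part is of the order of $\ln|t_n|$.
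So $l_nt_n \ln|t_n| \to 0$ and $k_nt_n \to 0$.
Using (\ref{eqn:Conifold}) again,
$$Z_{\beta_n}(u_n) - r_n - l_n \Big(\frac{1}{2} + i\mathcal V\Big) \to 0.$$
Hence the limit $e^{i\theta} \inf m$ of $Z_{\beta_n}(u_n)$ lies in $\Lambda$.
It must be $0$, by the choice of $\ell$.
So for large $n$ we have $\beta_n = k_n\gamma_0$, with mass tending to zero,
and $\re t_n \neq 0$ because $\ell$ is not imaginary.
This contradicts Proposition \ref{prop:Initial}.
\end{proof}

\subsection{The remaining phases}

Suppose that $\Delta_u(\gamma) \neq 0$, and take $\gamma$ of least mass on its ray.
If $\gamma \notin \bZ\delta$, then $Z_\gamma$ is not constant.
Only countably many rays meet $\Lambda$,
so a small change of $u$ moves $Z_\gamma$ to a ray which misses $\Lambda$.
By Lemma \ref{lm:Persist} the discrepancy survives this change,
which is impossible by Proposition \ref{prop:Generic}.
So the lightest discrepancy on any ray, at any point of $M$, has the form $k\delta$.

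Among all of these choose one with $|k|$ minimal.
Then there is no discrepancy of mass less than $|k|$ anywhere on $M$.
By Lemma \ref{lm:Persist}, $\Delta_u(k\delta)$ is locally constant,
so it is a functional on $\Gamma$ which is invariant under monodromy.
Invariance under $\beta \mapsto \beta + \cor{\gamma_j, \beta}\gamma_j$ forces it to vanish on $\gamma_j$
for $j = 0, 1, 2$.
Thus $\Delta_u(k\delta) = 0$, a contradiction.
Therefore (\ref{eqn:Conjecture}) holds, and Theorem \ref{thm:Main} follows.

\end{document}
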